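\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\R}{\mathcal R}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathbf K}
\newcommand{\V}{\mathrm V}
\newcommand{\GV}{\mathrm{GV}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sgn}{\operatorname{sgn}}
\title{Bounded $(\g,\kk)$-modules and Deligne--Lusztig characters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
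\maketitle
\tableofcontents

\section{Notation and definitions}\label{Snot}
Fix a complex semisimple Lie algebra $\g$ and an algebraic subalgebra $\kk$ which is reductive in $\g$. Let $G$ be the simply connected group of $\g$, let $B=TN$ be a Borel subgroup, and put $X=G/B$, $Y=G/N$. Let $K\to G$ integrate the inclusion of $\kk$, where $K$ is the product of a simply connected semisimple group and a torus. The Killing form identifies $\g$ with $\g^*$. The null cone of $K$ in $\g$ is denoted by $\mathrm N_K$.

\begin{definition}
A \emph{$(\g,\kk)$-module} is a $\g$-module $M$ which is a direct sum of simple finite-dimensional $\kk$-modules. It has \emph{finite type} if all multiplicities in this sum are finite, and it is \emph{bounded} if they have a common bound. It has \emph{class} $\eta\in(\kk/[\kk,\kk])^*$ if the $\kk$-module $M\otimes\C_{-\eta}$ integrates to $K$.
\end{definition}
Every simple $(\g,\kk)$-module has a class, which is unique modulo characters of $K$. We write $\V(M)$ and $\GV(M)$ for the associated varieties of $M$ and of $\Ann M$. For simple $M$ the latter is the closure of a nilpotent orbit.

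\begin{definition}
A nilpotent orbit $\OO\subset\g$ is \emph{coisotropic} if its generic $K$-orbits are coisotropic. It is \emph{tame} if $\overline\OO\cap\kk^\perp\subset\mathrm N_K$.
\end{definition}

The letter $\lambda$ stands for a regular dominant weight, $\chi_\lambda$ for its central character ($\chi_\rho$ being trivial), and $W_\lambda$ for its integral Weyl group. An irreducible character $\sigma$ of $W_\lambda$ determines a nilpotent orbit $\OO_\sigma$: take the special character in the family of $\sigma$, apply truncated induction to the Weyl group of $\g$, and then the Springer correspondence. The trivial character gives the regular orbit. A primitive ideal $I\supset\ker\chi_\lambda$ determines a cell representation $V_I$ of $W_\lambda$, see Subsection~\ref{SScell}.

\begin{definition}
Let $\KK$ be the complex vector space whose basis is the set of simple $(\g,\kk)$-modules of finite type with central character $\chi_\lambda$ and class $\eta$. The group $W_\lambda$ acts on $\KK$ by coherent continuation. We denote the multiplicity of $\sigma$ in $\KK$ by $m_\sigma=m_\sigma(\lambda,\eta)$.
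\end{definition}

Call $(\lambda,\eta)$ \emph{rational} if $n(\lambda,\eta)$ is a character of $T\times K$ for some $n>0$. In this case take a prime power $q\equiv1\pmod n$ and a split reduction of $K\to G$ over $\F_q$. For $w\in W_\lambda$, the maximal torus of $G(\F_q)$ of type $w$ is $X_*(T)/(qw-1)X_*(T)$, and it has the character $y\mapsto e^{2\pi i\langle\lambda,y\rangle}$. Let $R_w$ be the corresponding Deligne--Lusztig virtual character~\cite{DL}. Thus $R_1$ is a principal series character. Applied to the torus $K/[K,K]$, the same rule attaches to $\eta$ a character $\theta_\eta$ of $K(\F_q)$.

A statement holds \emph{for all suitable $q$} if every sufficiently large prime has a power $q_0$ such that the statement holds for all powers $q$ of $q_0$.

\section{Introduction and brief statements of results}\label{Stro}
The classification of simple $(\g,\kk)$-modules of finite type was proposed by I.~Penkov, V.~Serganova and G.~Zuckerman \cite{PSZ,PZ}. Within this program, Penkov and Serganova singled out the bounded modules~\cite{PS1}, whose prototypes are the weight modules classified by O.~Mathieu~\cite{Ma}.

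Three general facts are known. A.~Petukhov proved that simple modules of finite type are holonomic~\cite{Pe1}. He conjectured there, and proved in~\cite{Pe2}, that a simple $(\g,\kk)$-module $M$ is bounded exactly when the open orbit of $\GV(M)$ is coisotropic. M.~Kitagawa proved a finiteness theorem for the set of simple modules of finite type~\cite{Ki}.

These results do not tell us how many bounded modules a given primitive ideal has, or whether it has any. The answer has been found for symmetric and spherical subalgebras \cite{LV,BV2,MS}, for Cartan subalgebras~\cite{Ma}, for $\mathfrak{sl}_2$-subalgebras in rank two~\cite{PS2}, and for four series of pairs attached to $\mathrm S^2V$ and $\Lambda^2V$ \cite[Theorems 2.9 and 2.16]{Pe1}. Each case uses an action with finitely many orbits or an explicit construction of the modules. In general neither is available.

We answer the question for all pairs $(\g,\kk)$ by one formula. It applies to every tame orbit, and all coisotropic orbits are tame (Lemma~\ref{Ltame}).

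\begin{theorem}\label{Tmain}
Let $(\lambda,\eta)$ be rational and let $\OO_\sigma$ be tame. Then, for all suitable $q$,
$$m_\sigma(\lambda,\eta)=\frac1{|W_\lambda|}\sum_{w\in W_\lambda}\sgn(w)\,\sigma(w)\,\langle R_w,\theta_\eta\rangle_{K(\F_q)}.\eqno(1)$$
\end{theorem}
The proof is given in Section~\ref{Strace}. By the Deligne--Lusztig character formula, the right side of (1) is a finite sum involving only Green functions and roots of unity.

The next theorem, proved in Section~\ref{Sirr}, reduces arbitrary parameters to rational ones. Let $\mathbb T$ be the torus of rank one local systems on $T\times K/[K,K]$. The numbers $m_\sigma$ depend only on the point $s=\exp(\lambda,\eta)\in\mathbb T$, and rational parameters give the torsion points. A \emph{torsion coset} is a translate of a subtorus by a torsion point.

\begin{theorem}\label{Tirr}
Let $s\in\mathbb T$ be arbitrary and let $S$ be the smallest torsion coset containing $s$. On some Zariski open neighbourhood of $s$ in $S$, the group $W_\lambda$ and all $m_\sigma$ with $\OO_\sigma$ tame are constant. Hence these multiplicities are given by (1), evaluated at a general torsion point of $S$.
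\end{theorem}

The multiplicities determine the number of simple modules. We prove the following statement in Subsection~\ref{SScell}.

\begin{theorem}\label{Tcount}
a) Let $I\supset\ker\chi_\lambda$ be a primitive ideal whose associated variety is the closure of a tame orbit. The number of simple $(\g,\kk)$-modules of class $\eta$ with annihilator $I$ equals
$$\sum_\sigma[V_I:\sigma]\,m_\sigma.$$
b) Let $\nu\in\lambda+X^*(T)$ be dominant, possibly singular, with stabilizer $W_\nu$. The number of simple bounded $(\g,\kk)$-modules of class $\eta$ with central character $\chi_\nu$ equals
$$\sum_{\OO_\sigma\ \mathrm{coisotropic}}m_\sigma\dim\sigma^{W_\nu}.$$
\end{theorem}

The finite group also determines the supports of the modules. Petukhov showed that the support in $X$ of a simple module of finite type belongs to a finite list $\mathrm L_{\g,\kk}$ of subvarieties \cite[Theorem 2.3]{Pe1}. Let $\Omega$ be a closed union of tame orbits, for instance the union of all coisotropic ones. Let $\mathcal W\subset W_\lambda$ be the union of the two-sided cells whose orbits lie in $\Omega$.

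For rational $(\lambda,\eta)$ we view $\mathcal F=\Hom_{K(\F_q)}(\theta_\eta,R_1)$ as a space of functions on $Y(\F_q)$. The Kazhdan--Lusztig elements $C_w$ of the Hecke algebra of $R_1$ act on it, and we put $\mathcal F^\Omega=\sum_{w\in\mathcal W}C_w\mathcal F$. The localization of a simple module $M\in\KK$ with $\GV(M)\subset\Omega$ has a counterpart over $\F_q$, with a Frobenius trace function $f_M$ (Section~\ref{Strace}).

\begin{theorem}\label{Tbasis}
For infinitely many powers $q$ of every large prime, the functions $f_M$ form a basis of $\mathcal F^\Omega$. Moreover, let $L$ be a union of members of $\mathrm L_{\g,\kk}$. Then the $f_M$ with $M$ supported in $L$ form a basis of the space of functions in $\mathcal F^\Omega$ which vanish outside the preimage of $L$.
\end{theorem}

In Section~\ref{Sex} we recover numbers from \cite{Pe1} and \cite{PS2}. We also treat a case that appears to be new: for a principal $\mathfrak{sl}_2$ in $G_2$, the Joseph ideal annihilates exactly nine simple $(\g,\kk)$-modules.

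We do not count the modules of finite type attached to orbits which are not tame, and we do not compute $\kk$-characters. Tameness cannot be dropped from Theorem~\ref{Tmain}: for $\g=\mathfrak{sl}_2$, $\kk=0$, $\lambda=\rho$ and trivial $\sigma$, the right side of (1) equals $q$.

For symmetric $\kk$ the left side of (1) was computed by Barbasch and Vogan~\cite{BV2}, and the multiplicities on the right by Lusztig~\cite{Lu2}. Theorem~\ref{Tcount} is analogous to the counts of finite-dimensional modules over finite $W$-algebras in \cite{LO,BL}. Tameness is closely related to the sphericity condition of Aizenbud and Gourevitch~\cite{AG}.

The proof averages a Kazhdan--Lusztig kernel over $K$. Holonomicity forces the result to be composed of external products, so its trace can be computed on the graph of Frobenius. Kitagawa~\cite{Ki} used such averaging, in the form of the Zuckerman functor, for finiteness results. The computation on the graph is a sheaf version of the Shintani descent identity of Asai and Digne--Michel, see~\cite{DM}. Traces of Frobenius on categories with restricted singular support are central to~\cite{AGK}.

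\section{Preliminaries}
\subsection{Tame orbits}
We need two results of \cite[Subsection 3.5 and Section 4]{Pe1}. Let $M$ be a finitely generated $(\g,\kk)$-module.
\begin{itemize}
\item[(P1)] We have $\V(M)\subset\kk^\perp$, and $M$ has finite type if and only if $\V(M)\subset\mathrm N_K$.
\item[(P2)] If $M$ has finite type and a central character, then its localization is holonomic, so $M$ has finite length. If in addition $M$ is simple, then $\GV(M)$ is the closure of $G\cdot\V(M)$.
\end{itemize}
In particular, $M$ has finite type whenever $\GV(M)$ consists of tame orbits.

\begin{lemma}\label{Ltame}
Coisotropic orbits are tame.
\end{lemma}
\begin{proof}
Let $\OO$ be coisotropic. Then $\C[\overline\OO]^K$ is Poisson commutative~\cite{Vi}. If $\OO$ is not tame, some nonzero $x\in\overline\OO\cap\kk^\perp$ has a closed $K$-orbit. Its stabilizer $S$ is reductive. Hence $\g^S$ is reductive and contains an element $h$ with $[h,x]=2x$.

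Consider the form $\omega(a,b)=(x,[a,b])$ on $\g^S$, and let $A$ be the $\omega$-orthogonal of $\kk^S$. By Luna's slice theorem, $A$ is the space of differentials at $x$ of the $K$-invariant polynomials on $\g$. So $\omega$ vanishes on $A$, which gives $A\subset\kk^S+\g_x^S$. As $x\in\kk^\perp$, we have $h\in A$. Therefore $[k,x]=2x$ for some $k\in\kk$. Then $0\in\overline{Kx}$, a contradiction.
\end{proof}

\subsection{Sheaves and coherent continuation}\label{SSsh}
We use sheaf notation for the operations on holonomic $\mathcal D$-modules, and identify regular holonomic modules with perverse sheaves.

Localization~\cite{BB1} turns $\g$-modules with central character $\chi_\lambda$ into $\mathcal D$-modules on $Y$ which are $T$-equivariant with respect to a multiplicative local system $\LL_\lambda$. Modules of class $\eta$ become $K$-equivariant with respect to a multiplicative local system $\LL_\eta$. The two local systems are attached to $\lambda$ and $\eta$ by the same rule, since the equivariance is that of a function with $f(kgt)=k^{-\eta}t^{\rho-\lambda}f(g)$.

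For $w\in W_\lambda$, the $G\times T\times T$-orbit in $Y\times Y$ indexed by $w$ carries a unique rank one local system which is equivariant for $G$ and for $(\LL_\lambda,\LL_\lambda^{-1})$. Place it in degree $-\ell(w)$. Let $\Delta_w$ be its extension by zero and $\B_w$ its intermediate extension. Convolution is defined by
$$\B*\N=p_{1!}(\B\otimes p_2^*\N),$$
where the tensor product is first descended to $Y\times X$. The following facts are standard, see \cite{BB2,BG,LY}.
\begin{itemize}
\item[(A)] The rule $[\Delta_w]\mapsto w$ identifies the span of the classes $[\Delta_w]$ with $\C[W_\lambda]$. The $[\B_w]$ form another basis. The functors $\Delta_w*$ are the intertwining functors, and on Grothendieck groups they give coherent continuation.
\item[(B)] Restriction to $Y\times\{\mathrm{pt}\}$ sends the $\Delta_w$ and $\B_w$ to the Verma modules and the simple modules $L_w$ of a block of category $\OO$. For regular dominant twists, the global sections of $\B_w$ form a simple Harish-Chandra bimodule. Its left annihilator is $\Ann L_w$, and its right annihilator has the same associated variety. The ideal $\Ann L_w$ annihilates the global sections of every cohomology module of $\B_w*\N$.
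\end{itemize}

\subsection{Cells}\label{SScell}
Let $I$ be an intersection of primitive ideals containing $\ker\chi_\lambda$. Denote by $J_I\subset\C[W_\lambda]$ the span of the $[\B_w]$ with $IL_w=0$. It is a right ideal by (B). For primitive $I$ the cell representation is $V_I=J_I/\sum_{I'\supsetneq I}J_{I'}$. Let $\KK^I\subset\KK$ be the span of the simple modules annihilated by $I$.

\begin{lemma}\label{Lcell}
We have $\KK^I=J_I\KK$.
\end{lemma}
\begin{proof}
The inclusion $J_I\KK\subset\KK^I$ follows from (B).

Give $\C[W_\lambda]$ the form for which the Verma modules are orthonormal. Let $\Delta$ be the dominant Verma module. The indecomposable projective functors of the block form a basis of $\C[W_\lambda]$ which is stable under adjunction, and their values on $\Delta$ form the basis dual to the $[L_w]$, see~\cite{BG}. Since $J_I$ is a right ideal, $aJ_I=0$ if and only if $a^*[\Delta]\perp J_I$. So the left annihilator of $J_I$ is spanned by classes of projective functors.

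Such a functor is exact, hence it kills every $L_w$ with $IL_w=0$. Whether a projective functor kills a simple module depends only on the annihilator of the module~\cite{Vo2}. By Duflo's theorem the functor therefore kills $\KK^I$. Writing $J_I=e\,\C[W_\lambda]$ with $e^2=e$, we obtain $(1-e)\KK^I=0$.
\end{proof}

Now let $\Omega$ be a closed union of nilpotent orbits, and let $I$ be the intersection of the primitive ideals over $\ker\chi_\lambda$ with associated variety in $\Omega$. In this case we write $J_\Omega$ and $\KK^\Omega$ for $J_I$ and $\KK^I$. By \cite{BV1,Jo},
$$J_\Omega=\operatorname{span}\{[\B_w]\mid w\in\mathcal W\}=\bigoplus_{\OO_\sigma\subset\Omega}\operatorname{End}\sigma,\eqno(2)$$
where $\mathcal W=\{w\mid\GV(L_w)\subset\Omega\}$ is the set introduced in Section~\ref{Stro}. By Lemma~\ref{Lcell}, $\KK^\Omega$ is the sum of the $\sigma$-isotypic components of $\KK$ with $\OO_\sigma\subset\Omega$. If $\Omega$ consists of tame orbits, then $\dim\KK^\Omega<\infty$ by Corollary~\ref{Cfin} below.

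\begin{proof}[Proof of Theorem~\ref{Tcount}]
a) By (P1), all simple $(\g,\kk)$-modules annihilated by $I$ have finite type. Lemma~\ref{Lcell} gives $\dim\KK^I=\sum_\sigma[J_I:\sigma]m_\sigma$. The right ideal $J_I$ has a filtration whose quotients are the $V_{I'}$ for the primitive ideals $I'\supseteq I$. The claim follows by descending induction on $I$.

b) Let $\Omega$ be the union of the coisotropic orbits. It is closed \cite[Subsection 3.3]{Pe1}, and its orbits are tame by Lemma~\ref{Ltame}. By~\cite{Pe2}, a simple module $M$ is bounded exactly when $\GV(M)\subset\Omega$. By the translation principle \cite[Chapter 7]{Vo1}, translation from $\lambda$ to $\nu$ identifies the $W_\nu$-coinvariants of $\KK^\Omega$ with the span of the simple modules of class $\eta$ and central character $\chi_\nu$ satisfying $\GV(M)\subset\Omega$.
\end{proof}

\section{Averaged kernels}\label{Sav}
From now on $\Omega$ is a closed union of tame orbits. In this section $(\lambda,\eta)$ is arbitrary. Define $a,p\colon K\times Y\times Y\to Y\times Y$ by $a(k,x,y)=(kx,y)$ and $p(k,x,y)=(x,y)$. Put
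$$\R_w=p_!(\LL_\eta^{-1}\otimes a^*\B_w).$$
This is a complex with regular holonomic cohomology. It is $K$-equivariant in each variable, with respect to $\LL_\eta$ and $\LL_\eta^{-1}$. If $\N$ is the localization of a module in $\KK$, then $\B_w*\N$ is equivariant with respect to $\LL_\eta$. So base change gives
$$\R_w*\N\cong R\Gamma_c(K)\otimes(\B_w*\N).\eqno(3)$$

\begin{proposition}\label{Pprod}
Let $w\in\mathcal W$. Every composition factor of every cohomology module of $\R_w$ is an external product $\M\boxtimes\M'$, where $\M$ is the localization of a simple module in $\KK^\Omega$.
\end{proposition}
\begin{proof}
Verdier duality preserves external products and singular supports, so we first study the dual of $\R_w$. Up to a shift it is $p_*(\LL_\eta\otimes a^*\B)$, where $\B$ is dual to $\B_w$. Choose regular dominant twists in both variables, and let $H$ be the bimodule of global sections of $\B$. As $\B$ and $\B_w$ have the same singular support, both annihilators of $H$ have associated variety in $\Omega$.

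The global sections of the direct image are computed by the de Rham complex of $K$ with coefficients in $\C[K]\otimes H$. The second copy of $\g$ acts on this complex through $H$ alone. Since $\B$ is $G$-equivariant, the same direct image is obtained by averaging in the second variable, and then the first copy of $\g$ acts through $H$ alone.

Consequently every composition factor $S$ is a simple $(\g\oplus\g,\kk\oplus\kk)$-module on which each copy of $\g$ acts with an annihilator whose associated variety lies in $\Omega$. Take a nonzero cyclic submodule of $S$ for the first copy of $\g$. Its associated variety lies in $\Omega\cap\kk^\perp\subset\mathrm N_K$. By (P1) and (P2) it has finite length, so it contains a simple module $M$. Now $S$ is simple and $\operatorname{End}_\g M=\C$, whence
$$S\cong M\otimes\Hom_\g(M,S).$$

Thus the composition factors of $\R_w$ are external products $\M\boxtimes\M'$, and the moment map sends the singular support of $\M$ into $\Omega\cap\kk^\perp$. By (P1) and (P2), the simple module corresponding to $\M$ lies in $\KK^\Omega$.
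\end{proof}

Let $\M_1,\dots,\M_r$ be the distinct first factors which occur in Proposition~\ref{Pprod} as $w$ runs over $\mathcal W$. Let $\M'_j$ be the distinct second factors. All of them are regular holonomic.

\begin{corollary}\label{Cfin}
The $\M_i$ are the localizations of all the simple modules in $\KK^\Omega$.
\end{corollary}
\begin{proof}
Let $w\in\mathcal W$ and let $\N$ be as in (3). By Proposition~\ref{Pprod}, all composition factors of $\R_w*\N$ are among the $\M_i$. By (3) the same holds for $\B_w*\N$. So the $[\M_i]$ span $J_\Omega\KK=\KK^\Omega$.
\end{proof}

\section{The trace formula}\label{Strace}
In this section $(\lambda,\eta)$ is rational, so $\LL_\lambda$ and $\LL_\eta$ are Kummer sheaves of finite order. The complexes $\B_w$ and $\R_w$, and hence the sheaves $\M_i$ and $\M'_j$, are then of geometric origin.

Only finitely many objects and operations are involved. By \cite[\S6.1]{BBD} we may transport them to $\overline{\mathbb Q}_\ell$-sheaves in any sufficiently large characteristic. This preserves simplicity and the composition multiplicities of $\Delta_w$, $\R_w$ and $\B_w*\M_i$. For all suitable $q$ these objects are defined over $\F_q$. Denote by $F$ the $q$-th power Frobenius morphism.

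Let $A=\mathbb Z[\overline{\mathbb Q}_\ell^\times]$ be the Grothendieck ring of finite-dimensional Frobenius modules, and let $\dim\colon A\to\mathbb Z$ be the dimension. Put $\kappa=[R\Gamma_c(K)]\in A$. If $\mathbb L$ is the class of the eigenvalue $q$, then $\kappa$ is a power of $\mathbb L$ times a product of elements $\mathbb L^d-1$ with $d>0$. Since $q$ has infinite order, $\kappa$ is not a zero divisor.

Let $\gamma\colon Y\to Y\times Y$ be the map $y\mapsto(y,Fy)$. We have $F^*\LL_\lambda\cong\LL_\lambda$. So the pullback under $\gamma$ of any of our complexes on $Y\times Y$ descends to $X$, and we use the same notation for the descended complex.

The group $K(\F_q)$ acts on $R\Gamma_c(X,\gamma^*\B_w)$ and commutes with Frobenius. We write $R\Gamma_c(X,\gamma^*\B_w)_\eta$ for the $\theta_\eta$-isotypic summand. Here we match the Kummer sheaves with the characters of Section~\ref{Snot}, using the same rule for $\lambda$ and $\eta$ as in Subsection~\ref{SSsh}. Another choice of rule replaces all the characters by Galois conjugates simultaneously, which does not affect the integers $\langle R_w,\theta_\eta\rangle$.

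\begin{lemma}\label{Llang}
In $A$ we have $[R\Gamma_c(X,\gamma^*\R_w)]=\kappa\,[R\Gamma_c(X,\gamma^*\B_w)_\eta]$.
\end{lemma}
\begin{proof}
By base change, the left side is the class of the cohomology with compact supports of the complex $\mathcal E$ on $K\times X$ with stalks
$$\LL_\eta^{-1}(k)\otimes\B_w(kx,Fx).$$
By Lang's theorem, the map
$$\pi\colon K\times X\to K\times X,\qquad(h,y)\mapsto(F(h)h^{-1},hy),$$
is a Galois covering with group $K(\F_q)$. An element $u$ of this group acts by $(h,y)\mapsto(hu^{-1},uy)$.

If $(k,x)=\pi(h,y)$, then $(kx,Fx)=(F(h)y,F(h)Fy)$. Moreover $\B_w$ is $G$-equivariant. The Lang map trivializes $\LL_\eta^{-1}$, and the Galois group acts on the trivialization by $\theta_\eta^{-1}$. Therefore
$$\pi^*\mathcal E\cong(\overline{\mathbb Q}_\ell\boxtimes\gamma^*\B_w)\otimes\theta_\eta^{-1}$$
as $K(\F_q)$-equivariant complexes. As $K$ is connected, its translations act trivially on $H_c^*(K)$. Taking cohomology and then $K(\F_q)$-invariants proves the lemma.
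\end{proof}

\begin{proposition}\label{Ptrace}
For $w\in\mathcal W$, the trace of $[\B_w]$ on $\KK^\Omega$ equals the Euler characteristic of $R\Gamma_c(X,\gamma^*\B_w)_\eta$.
\end{proposition}
\begin{proof}
By Section~\ref{Sav} there are elements $c_{ij},a_{ik}\in A$ such that, over $\F_q$,
$$[\R_w]=\sum_{i,j}c_{ij}[\M_i\boxtimes\M'_j],\qquad[\B_w*\M_k]=\sum_ia_{ik}[\M_i].\eqno(4)$$
The matrix of $[\B_w]$ on $\KK^\Omega$ is $(\dim a_{ik})$.

The product $\M'_j\otimes\M_k$ descends to $X$. Let $g_{jk}\in A$ be the class of $R\Gamma_c(X,\M'_j\otimes\M_k)$. Comparing the coefficients of $[\M_i]$ in (3), we get $\kappa a_{ik}=\sum_jc_{ij}g_{jk}$. Hence
$$\kappa\sum_ia_{ii}=\sum_{i,j}c_{ij}g_{ji}.$$

Since $\M'_j$ is defined over $\F_q$, there is a canonical isomorphism $F^*\M'_j\cong\M'_j$. Thus $\gamma^*(\M_i\boxtimes\M'_j)\cong\M_i\otimes\M'_j$. By (4) and Lemma~\ref{Llang},
$$\sum_{i,j}c_{ij}g_{ji}=[R\Gamma_c(X,\gamma^*\R_w)]=\kappa\,[R\Gamma_c(X,\gamma^*\B_w)_\eta].$$
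It remains to cancel $\kappa$ and then apply $\dim$.
\end{proof}

We can now prove the two theorems on rational parameters.

\begin{proof}[Proof of Theorem~\ref{Tmain}]
Take $\Omega=\overline{\OO_\sigma}$. Let $\varphi$ be the linear form on $\C[W_\lambda]$ with
$$\varphi(y)=\sgn(y)\langle R_y,\theta_\eta\rangle_{K(\F_q)}\qquad(y\in W_\lambda).$$
The complex $\gamma^*\Delta_y$ is the extension by zero of a rank one local system on the Deligne--Lusztig variety of type $y$, placed in degree $-\ell(y)$. The alternating sum of the cohomology groups of this local system is $R_y$, see \cite[\S1]{DL} and \cite[Chapter 2]{Lu1}. So the Euler characteristic of $R\Gamma_c(X,\gamma^*\Delta_y)_\eta$ is $\varphi(y)$.

By additivity, the Euler characteristic in Proposition~\ref{Ptrace} equals $\varphi([\B_w])$. Hence $\varphi$ coincides with the character of $\KK^\Omega$ on the ideal $J_\Omega$. By (2) this ideal contains the element $|W_\lambda|^{-1}\sum_y\sigma(y)y$, whose trace on $\KK^\Omega$ is $m_\sigma$. This gives (1).
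\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tbasis}]
We work over $\F_{q^m}$. Let $f_i$ be the trace function of $\M_i$. The operator $C_w$ is convolution with the trace function of $\B_w$. On $\mathcal F$, convolution with the trace function of $\R_w$ is $|K(\F_{q^m})|\,C_w$. So the first equality in (4) shows that $\mathcal F^\Omega$ lies in the span of the $f_i$.

Put the matrices $(a_{ik})$ for all $w\in\mathcal W$ side by side. As $J_\Omega\KK^\Omega=\KK^\Omega$, the resulting matrix has a nonzero $r\times r$ minor $\sum_\alpha n_\alpha[\alpha]\in A$. The sum $\sum_\alpha n_\alpha\alpha^m$ is nonzero for infinitely many $m$. For these $m$, the second equality in (4) shows that every $f_i$ lies in $\mathcal F^\Omega$.

Finally, let $U\subset Y$ be the preimage of $X\setminus L$, where $L$ may be empty. There are finitely many choices of $L$. The nonzero restrictions $\M_i|_U$ are geometrically simple, pairwise non-isomorphic perverse sheaves, and they are pure. After normalizing their weights, the Gram matrix of their trace functions tends to the identity as $m\to\infty$ \cite[\S1.7]{Ka}. So these functions are linearly independent for large $m$. Both assertions follow.
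\end{proof}

\section{Irrational parameters}\label{Sirr}
We use the following theorem of Simpson and Budur--Wang \cite{Si,BW}. Let $Z\subset\mathbb T$ be \emph{absolute constructible}: for every automorphism $\tau$ of the field $\C$, the set $\exp(\tau(\exp^{-1}Z))$ is constructible and defined over $\overline{\mathbb Q}$. Then $Z$ is obtained from torsion cosets by finitely many unions, intersections and complements.

\begin{proof}[Proof of Theorem~\ref{Tirr}]
Let $\Omega$ be the union of all tame orbits. Let $\mathbb T'\subset\mathbb T$ be the locally closed set of parameters with the same integral root system as $s$. The group $W_\lambda$, the orbits $\OO_\sigma$ and the set $\mathcal W$ are constant on $\mathbb T'$. Let $Z\subset\mathbb T'$ be the set on which all $m_\sigma$ with $\OO_\sigma\subset\Omega$ take the same values as at $s$. We check that $Z$ is absolute constructible.

By Corollary~\ref{Cfin}, the representation $\KK^\Omega$ has a description in terms of constructible sheaves alone. Its basis consists of the first factors $\M_i$ of the composition factors of the $\R_w$ with $w\in\mathcal W$. The element $y\in W_\lambda$ acts by $[\M_i]\mapsto[\Delta_y*\M_i]$. This description makes sense over any algebraically closed coefficient field of characteristic zero.

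Let $D\subset\mathbb T'$ be an irreducible subvariety defined over $\overline{\mathbb Q}$. At the geometric generic point of $D$ the description involves finitely many sheaves, morphisms and operations. They are defined over a finitely generated domain containing the coordinate ring of an affine open part of $D$. After inverting one element of this domain, the operations and composition series commute with specialization. The simple sheaves also remain simple and pairwise non-isomorphic. This is generic freeness for constructible sheaves, as used in \cite{Dr,BW}.

So the isomorphism class of $\KK^\Omega$ is constant on a dense open subset of $D$ defined over $\overline{\mathbb Q}$. By noetherian induction, $Z$ is constructible and defined over $\overline{\mathbb Q}$.

On the other hand, the numbers $m_\sigma$ are defined algebraically in terms of $(\g,\kk,\lambda,\eta)$. They are unchanged when an automorphism $\tau$ of $\C$ is applied to all four data. Hence $\exp(\tau(\exp^{-1}Z))$ is a set of the same kind for the conjugate pair of Lie algebras. It is therefore also constructible and defined over $\overline{\mathbb Q}$.

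Thus $Z$ is a finite union of sets, each of which is a torsion coset with finitely many torsion cosets removed. Take one of these sets which contains $s$. Its ambient coset contains $S$, and none of the removed cosets does. So $Z$ contains an open neighbourhood of $s$ in $S$. Torsion points are dense in $S$, which completes the proof.
\end{proof}

\section{Examples}\label{Sex}
If $I$ is the maximal ideal over $\ker\chi_\lambda$, then $V_I=\sgn$. Suppose that the corresponding orbit is tame. By Theorems~\ref{Tmain} and~\ref{Tcount}, the number of simple modules of class $\eta$ annihilated by $I$ is
$$\langle R,\theta_\eta\rangle_{K(\F_q)},\qquad\text{where}\quad R=\frac1{|W_\lambda|}\sum_{w\in W_\lambda}R_w.$$
Below, $q-1$ is assumed to be sufficiently divisible.

\subsection{The minimal orbit of $\mathfrak{sl}(W)$}
Let $n=\dim W\ge3$. If $W_\lambda=S_{n-1}$, then $R$ is realized on the functions on $W(\F_q)\setminus0$, or on its dual, which are homogeneous with respect to a nontrivial character $\theta$. If $\lambda$ is integral, each of the $n-1$ primitive ideals attached to the minimal orbit leads, through (1), to the functions on $\mathbb P(W)(\F_q)$ modulo constants.

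Take $W=\Lambda^2V$ with $\dim V=2k\ge6$, and $K=\mathrm{SL}(V)$. The nonzero $K(\F_q)$-orbits are the $k-1$ degenerate rank strata and the nonzero level sets of the Pfaffian. The equation $\psi^k=\theta$ has $k$ solutions in characters $\psi$ of $\F_q^\times$. So there are $k$ simple modules in the first case, and $2k-2$ for each ideal in the second. These are the numbers obtained from perverse sheaves and quivers in~\cite{Pe1}.

\subsection{The minimal orbit of $\mathfrak{sp}_{2n}$}
If $\lambda$ is a Shale--Weil weight, that is, a regular weight with coordinates in $\frac12+\mathbb Z$, then $W_\lambda$ has type $D_n$. In this case $R$ is the sum of the two even Weil characters, each of degree $(q^n+1)/2$. No invariant Lagrangian subspace of $\C^{2n}$ is needed to apply the formula.

For instance, let $K=\mathrm{SL}_2$ act on $\mathrm S^3\C^2$. A full Weil character takes the value $q^2$ at $1$, the value $q$ on the $q(q+1)$ elements of order $3$, and the values $\pm\sqrt q$ on the two nontrivial unipotent classes. It equals $1$ elsewhere. Its average is $2$, and all invariant vectors are even. So there are four simple modules, in agreement with~\cite{PS2}.

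\subsection{The principal $\mathfrak{sl}_2$ in $G_2$}
The minimal orbit $\OO$ has dimension $6$, and we claim that it is tame. Suppose that $x\in\OO\cap\kk^\perp$ has a closed $K$-orbit. Its stabilizer is reductive. It contains no nontrivial torus, since such a torus fixes only a Cartan subalgebra of $\g$. So the stabilizer is finite, and $[\kk,x]$ is Lagrangian in $T_x\OO$. The tangent vector $x$ is orthogonal to $[\kk,x]$. Hence $x\in[\kk,x]$, which is impossible for a closed orbit.

For the Joseph ideal, $W_\lambda\cong S_3$ is generated by the reflections in the short roots. Assume $q\equiv1\pmod{120}$. A root of height $j$ takes the value $a^{2j}$ on $t(a)=\operatorname{diag}(a,a^{-1})$, and the positive long roots have heights $1$, $4$ and $5$. The character formula of \cite[Theorem 4.2]{DL} gives the following values of $R$ on $\mathrm{SL}_2(\F_q)$:
\begin{itemize}
\item $q^3+1$ at $\pm1$, and $1$ on the $2(q^2-1)$ elements which are not semisimple;
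\item $0$ on the noncentral elements of nonsplit tori, because $-1\notin W_\lambda$;
\item $q+1$ at $t(a)$ for the $14$ elements $a$ of order $4$, $5$, $8$ or $10$;
\item $\psi(a)+\psi(a)^{-1}$ at $t(a)$ for all other $a\ne\pm1$, where $\psi$ is a cubic character.
\end{itemize}
The sum of the values is
$$2(q^3+1)+2(q^2-1)+\tfrac12q(q+1)\bigl(14(q-1)-4\bigr)=9q(q^2-1).$$
Hence the Joseph ideal of $G_2$ annihilates exactly nine simple $(\g,\kk)$-modules, and all of them have finite type.

\end{document}
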